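\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cJ}{\mathcal J}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Vor}{\operatorname{Vor}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\w}{\operatorname{w}}

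\begin{document}

\title[Weak Jacobi forms and Voronoi cells]{Weights of weak Jacobi forms and the sharp slicing inequality for Voronoi cells}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The weak Jacobi forms of index $t$ for an even lattice $L$ make up a free module over the ring of $\SL_2(\ZZ)$ modular forms. The weights of its generators have been found only for special lattices. We prove for every $L$ that, as $t\to\infty$, the distribution of these weights is bounded in the convex order by an explicit measure attached to the Voronoi cell of $L$. The bound is attained in every rank. From it we deduce that, in every dimension, the cube has the largest isotropic constant among Voronoi cells of lattices and $\ZZ^n$ has the largest second moment among stable lattices, and we determine all cases of equality. By known reductions, the last result implies Minkowski's conjecture on products of linear forms.
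\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $L$ be an even positive-definite lattice of rank $n$. The space $J^{\w}_{*,L,t}$ of weak Jacobi forms of index $t$ for $L$ is a free module of rank $r(t)=t^n\det L$ over the ring $M_*$ of $\SL_2(\ZZ)$ modular forms. It is therefore described by the weights $k_1(t),\dots,k_{r(t)}(t)$ of its generators. For $A_1$ these go back to Eichler and Zagier \cite{EZ}. For the Weyl invariant forms of an irreducible root system other than $E_8$, the weights are given by Wirthm\"uller's theorem \cite{Wi}. Wang \cite{Wa} showed that this theorem fails for $E_8$, found the generators of index at most $4$, and proved that the weight is never below $-5t$. The case of $E_8$ was continued by Sun and Wang \cite{SuW1}, and Sakai \cite{Sa} identified the whole ring with a ring of covariants. Further results cover lattices of rank two \cite{WW}, and small indices for the Leech lattice \cite{SuW2} and for $D_{8d}^+$ \cite{LWZ}. Each of these works uses special features of its lattice. In this paper we treat all lattices at once.

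The answer is expressed through the Voronoi cell $\Vor(L)$. Let $\Cov(L)$ be the covariance matrix of the uniform distribution on $\Vor(L)$, with eigenvalues $\sigma_1\le\dots\le\sigma_n$. Its trace $I(L)$ is called the second moment of $L$. For a sequence $a=(a_0,\dots,a_n)$, let $\mu_a$ be the distribution of $a_0u_0+\dots+a_nu_n$, where $u$ is uniform on the simplex $u_i\ge0$, $\sum u_i=1$. Our first result is as follows.

\begin{theorem}[see Theorem \ref{th:weights}]\label{th:A}
Let $L$ be an even positive-definite lattice of rank $n$. Put
\begin{equation}\label{eq:a}
a_0=0,\qquad a_\ell=6\bigl(\sigma_1+\dots+\sigma_{\ell-1}+(\ell+1)\sigma_\ell\bigr),\quad 1\le\ell\le n.
\end{equation}
Then every non-zero weak Jacobi form of index $t$ for $L$ has weight at least $-a_nt$. For every convex function $g:\RR\to\RR$ we have
$$
\limsup_{t\to\infty}\frac1{r(t)}\sum_{i=1}^{r(t)}g\Bigl(-\frac{k_i(t)}{t}\Bigr)\le\int g\,d\mu_a .
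$$
Both bounds are attained for $L=nA_1$.
\end{theorem}

Suppose that $\Cov(L)=\sigma\cdot\mathrm{Id}$, which holds whenever the automorphism group of $L$ acts irreducibly. Then $a_\ell=12\sigma\ell$, and $\mu_a$ is the distribution of a sum of $n$ independent variables uniform on $[0,12\sigma]$. For example, the Leech lattice has $\sigma\approx0.06577$ (see \cite[Chapter 2]{CS}). For large $t$, the weights of its generators thus have mean about $-9.47t$ and standard deviation below $1.12t$.

Theorem \ref{th:A} can also be read as a restriction on Voronoi cells. The isotropic constant of a convex body $K\subset\RR^n$ is $(\det\Cov(K)/\vol(K)^2)^{1/2n}$. Klartag and Lehec \cite{KL} proved that it is bounded independently of $n$. According to the recent preprint \cite{OAI} it is maximized by the simplex, whose constant tends to $1/e$. Among centrally symmetric bodies the maximizer is conjectured to be the cube, whose constant is $1/\sqrt{12}$. The importance of this conjecture for Voronoi cells was pointed out by Regev and Stephens-Davidowitz \cite[\S6]{RS}. We prove it for the Voronoi cells of all lattices, integral or not. A lattice is called \emph{stable} if it has determinant $1$ and all its sublattices have determinant at least $1$.

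\begin{theorem}[see Theorems \ref{th:stable}, \ref{th:slicing}]\label{th:B}
Let $L\subset\RR^n$ be any lattice.
\begin{enumerate}
\item We have $\det\Cov(L)\le 12^{-n}\vol(\Vor(L))^2$, with equality if and only if $L$ has an orthogonal basis.
\item If $L$ is stable, then $I(L)\le n/12$, with equality if and only if $L\cong\ZZ^n$.
\end{enumerate}
\end{theorem}

It is known from \cite{Ma,RS,ShW,So} that (2) implies the bound $\sqrt n/2$ for the covering radius of stable lattices, and hence Minkowski's conjecture on products of inhomogeneous linear forms (see Corollary \ref{cor:Mink}). For earlier work on that conjecture, which reaches $n\le10$, we refer to \cite{Mc,KR}.

The proof has three steps. We regard Jacobi forms as sections of line bundles on the family of abelian varieties $\CC^n/(L+\tau L)$ over a modular curve, and we use the weak forms to extend the family over the cusps. First, we show that a subvariety of relative dimension $\ell$ in this family has normalized height at least $6(\sigma_1+\dots+\sigma_\ell)$. A related appearance of the second moment in height theory can be found in \cite{dJS}. Second, we pass from heights to weights by the following general result.

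\begin{theorem}[see Theorem \ref{th:slopes} for the precise statement]\label{th:C}
Let $\pi:Y\to B$ be a family of projective varieties of dimension $n$ over a curve, polarized by $N$, and let $a_0\le\dots\le a_n$. Assume that every horizontal subvariety of relative dimension $\ell$ has height at least $(a_0+\dots+a_\ell)/(\ell+1)$. Then, after normalization, the first cohomology of the twists of $\pi_*N^{s}$ is asymptotically no larger than for the projectivization of a sum of line bundles of degrees $a_0,\dots,a_n$.
\end{theorem}

This is in the spirit of Zhang's theorem on successive minima \cite{Zh}, and it concerns the limit distribution of slopes introduced by H.~Chen \cite{Che}. Its proof constructs a flag of generic hypersurfaces of very large degrees. Third, a weak Jacobi form of weight $-k$ vanishes to order at least $k$ at $z=0$. This forces many generators to have weight near zero, and a comparison with Theorem \ref{th:A} gives a lower bound for $\det L$. When $\Cov(L)$ is scalar, this bound is the inequality in Theorem \ref{th:B}~(1).

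The paper is organized as follows. In \S\ref{sec:2} we collect facts on Jacobi forms and Voronoi cells. The heights are estimated in \S\ref{sec:3}. Theorem \ref{th:C} is proved in \S\ref{sec:4}, which does not involve lattices. In \S\ref{sec:5} we prove Theorem \ref{th:A}, and in \S\ref{sec:6} we give the application to Voronoi cells.

Throughout, $\det L=\vol(\Vor(L))^2$ is the Gram determinant, $\min L$ is the least value of $|v|^2$ on $L\setminus\{0\}$, and $d(x)$ is the distance from $x\in\RR^n$ to $L$. We write $q=e^{2\pi i\tau}$, $x_+=\max(x,0)$ and $dd^c=\frac{i}{2\pi}\partial\bar\partial$. Varieties are reduced and irreducible.

\section{Background: weak Jacobi forms and Voronoi cells}\label{sec:2}

\subsection{Weak Jacobi forms}
Let $L\subset\RR^n$ be an even lattice with dual $L^*$.

\begin{definition}
A \emph{weak Jacobi form} of weight $k\in\ZZ$ and index $t\ge1$ for $L$ is a holomorphic function $\varphi$ on $\HH\times\CC^n$ such that
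\begin{align*}
\varphi(\tau,z+u\tau+v)&=e^{-\pi it((u,u)\tau+2(u,z))}\varphi(\tau,z),\\
\varphi\Bigl(\frac{a\tau+b}{c\tau+d},\frac z{c\tau+d}\Bigr)&=(c\tau+d)^ke^{\pi it\frac{c(z,z)}{c\tau+d}}\varphi(\tau,z)
\end{align*}
for $u,v\in L$ and $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\SL_2(\ZZ)$, and whose Fourier expansion contains no negative power of $q$.
\end{definition}

If the Taylor expansion of $\varphi\neq0$ at $z=0$ starts in degree $j$, then its leading coefficients are modular forms of weight $k+j$. Hence $j\ge-k$.

For each of the $r(t)$ classes $\gamma\in t^{-1}L^*/L$, put
$$
\theta_\gamma(\tau,z)=\sum_{x\in\gamma+L}q^{t|x|^2/2}e^{2\pi it(x,z)},\qquad e_\gamma=\frac{\theta_\gamma}{\eta^n},\qquad c_\gamma=\frac{t\,d(\gamma)^2}2-\frac n{24}.
$$
For fixed $\tau$, the $\theta_\gamma$ are a basis of the sections of the $t$-th power of an ample line bundle on $A_\tau=\CC^n/(L+\tau L)$. In weight $0$ and index $t$, the $e_\gamma$ transform by a unitary representation of $\SL_2(\ZZ)$ with finite image, namely a twist of the Weil representation. The order of $e_\gamma$ in $q$ is $c_\gamma$.

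Let $\Gamma\subset\Gamma(3)$ be a normal subgroup of finite index in $\SL_2(\ZZ)$. Let $B$ be the compactification of $B^\circ=\Gamma\backslash\HH$, let $\lambda$ be the line bundle of modular forms of weight one, and put $\delta=\deg\lambda$. All cusps have the same width $M$, and the widths add up to $12\delta$. The local weak Jacobi forms of weight $0$ and index $t$ for $\Gamma$ form a vector bundle $\cJ_t$ on $B$. A frame at the cusp $\infty$ is given by the functions $q^{-c_\gamma}e_\gamma$, and $\SL_2(\ZZ)$ carries it to the other cusps.

\begin{lemma}\label{lem:split}
The generators of $J^{\w}_{*,L,t}$ induce an isomorphism $\cJ_t\cong\bigoplus_i\lambda^{-k_i(t)}$. Moreover, $k_i(t)\le n/2$ and
\begin{equation}\label{eq:mean}
\lim_{t\to\infty}\frac1{r(t)}\sum_i\frac{-k_i(t)}t=6I(L).
\end{equation}
\end{lemma}

\begin{proof}
The bundle $\cJ_t$ comes from the compact modular orbifold $\PP(4,6)$, on which every vector bundle is a sum of powers of $\lambda$ (see \cite{CF}). This gives the first claim. Now take $\Gamma$ so small that it fixes the $e_\gamma$. They are then a frame of $\cJ_t$ over $B^\circ$, so $-\delta\sum k_i(t)=\deg\cJ_t=12\delta\sum c_\gamma$. This implies \eqref{eq:mean}, since $I(L)$ is the mean of $d^2$ on $\RR^n/L$. Finally, some $e_\gamma$ has a non-zero component in $\lambda^{-k_i(t)}$. This component is regular on $B^\circ$ and has order at least $-Mn/24$ at each cusp. Hence $-k_i(t)\ge-n/2$.
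\end{proof}

\subsection{Voronoi cells}
Here $L\subset\RR^n$ is any lattice. The matrix $\Cov(L)$ depends continuously on $L$, and the lattice vectors which define the facets of $\Vor(L)$ generate $L$. For a primitive sublattice $L'$, we identify $L/L'$ with the projection of $L$ to $L'^\perp$. The product $\Vor(L')\times\Vor(L/L')$ is a fundamental domain for $L$, while $\Vor(L)$ consists of the shortest representatives. Therefore
\begin{equation}\label{eq:sub}
I(L)\le I(L')+I(L/L'),
\end{equation}
with equality only if $\Vor(L)=\Vor(L')\times\Vor(L/L')$.

\begin{lemma}\label{lem:min}
We have $12\sigma_1\le\min L$. If equality holds and $v$ is a minimal vector, then $\ZZ v$ is an orthogonal summand of $L$.
\end{lemma}

\begin{proof}
The marginal density of $\Vor(L)$ in the direction of $v$ is even, log-concave and supported in $[-|v|/2,|v|/2]$. So its variance is at most $|v|^2/12$, with equality only if it is constant on this interval. In that case $v$ defines a facet $P$, and the prism spanned by $P$ and $P-v$ has the same volume as $\Vor(L)$. Hence it equals $\Vor(L)$, and all facet vectors other than $\pm v$ are orthogonal to $v$.
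\end{proof}

\section{Heights of subvarieties}\label{sec:3}
Let $\pi:Y\to B$ be a projective variety over a curve, $F$ a fibre, and $N$ a $\QQ$-line bundle on $Y$. A subvariety $W$ is \emph{horizontal} if it dominates $B$. If its relative dimension is $\ell$ and $N$ is relatively ample, its \emph{height} is
$$
h_N(W)=\frac{N^{\ell+1}\cdot W}{(\ell+1)\,N^\ell\cdot F\cdot W}.
$$

Let $L$ be even and $t\ge3$, and let $\Gamma$ fix the $e_\gamma$ of index $t$. The subalgebra of $\bigoplus_s\cJ_{st}$ generated by $\cJ_t$ defines a variety $Y_t\subset\PP(\cJ_t)$, whose fibres over $B^\circ$ are the $A_\tau$. Put $N=\cO(1)$. For large $s$, the sheaf $\pi_*N^s$ is a subsheaf of $\cJ_{st}$ of full rank. We set
$$
\kappa_0=0,\qquad\kappa_1=\frac{\min L}{12},\qquad\kappa_\ell=\sigma_1+\dots+\sigma_\ell\quad(2\le\ell\le n).
$$
The aim of this section is the following estimate.

\begin{proposition}\label{prop:height}
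There is a constant $C$, depending only on $L$, such that for large $t$ every horizontal subvariety $W\subset Y_t$ of relative dimension $\ell$ satisfies
$$h_N(W)\ge\delta(6\kappa_\ell t-C).$$
\end{proposition}

\subsection{An inequality on one fibre}
Fix $\tau$, and write $y=\operatorname{Im}\tau$ and $p=p(z)=\operatorname{Im}(z)/y$. Then $\beta=dd^c|p|^2$ is a flat K\"ahler form on $A_\tau$. We regard $L$-periodic functions of $p$ as functions on $A_\tau$. Let $Z\ne0$ be an effective cycle of dimension $\ell$ on $A_\tau$, and let $\nu$ be the probability measure on $Z$ proportional to $\beta^\ell$. For a continuous function $u$ with $\beta+dd^cu\ge0$, the Monge--Amp\`ere energy on $Z$ is
$$
E_Z(u)=\frac1{(\ell+1)\int_Z\beta^\ell}\sum_{j=0}^{\ell}\int_Zu\,(\beta+dd^cu)^j\wedge\beta^{\ell-j}.
$$
It is increasing in $u$, and $E_Z(u+c)=E_Z(u)+c$ for constants $c$. Define
$$
\psi_r(p)=\max_{x\in\RR^n}\bigl(r\,d(x)^2-|x-p|^2\bigr),\qquad r\in\RR.
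$$
This function is $L$-periodic. Moreover, $\psi_r(p)+|p|^2$ is a supremum of affine functions of $(r,p)$, so it is convex in $(r,p)$.

\begin{lemma}\label{lem:energy}
We have $E_Z(\psi_1)\ge\kappa_\ell$.
\end{lemma}

\begin{proof}
For $b\in\RR^n$ and a smooth point $z$ of $Z$, let $b^\perp$ be the component of $b$ orthogonal to $T_zZ$ for the standard Hermitian metric of $\CC^n$. We first show that
\begin{equation}\label{eq:energy}
E_Z(\psi_1)\ge\int_Z\bigl(d(p+b)^2-|b^\perp|^2\bigr)\,d\nu .
\end{equation}
On $\CC\times A_\tau$, with $r$ the real part of the first coordinate, consider
$$
v_r=\psi_r(p+(1-r)b),\qquad\Theta=dd^c|p+(1-r)b|^2 .
$$
The convexity noted above gives $\Theta+dd^cv\ge0$. The form $\Theta$ is the pull-back of $\beta$ under $(\zeta,z)\mapsto z-iy\zeta b$. Computing a Schur complement, we find
$$
\Theta^{\ell+1}=(\ell+1)\,|b^\perp|^2\,dd^c(r^2)\wedge\beta^\ell\quad\text{on }\CC\times Z .
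$$
We integrate the inequality
$$
0\le(\Theta+dd^cv)^{\ell+1}=\Theta^{\ell+1}+dd^c\Bigl(v\sum_{j=0}^\ell(\Theta+dd^cv)^j\wedge\Theta^{\ell-j}\Bigr)
$$
along $Z$. It follows that
$$
G(r)=E_Z(v_r)+r^2\int_Z|b^\perp|^2\,d\nu
$$
is convex. (To work with smooth forms, mollify $\psi$ in $(r,p)$ and pass to the limit.) We have $v_0=0$ and $v_r\ge r\,d(p+b)^2$. As $r\to0$ the functions $v_r$ tend to $0$ uniformly, so the measures $(\beta+dd^cv_r)^j\wedge\beta^{\ell-j}$ on $Z$ tend weakly to $\beta^\ell$. Hence $G(0)=0$ and $G(1)\ge G'(0+)\ge\int_Zd(p+b)^2d\nu$, which is \eqref{eq:energy}.

Now average \eqref{eq:energy} over $b\in\Vor(L)$. For each $z$, the mean of $d(p+b)^2$ is $\tr\Cov(L)$. The mean of $|b^\perp|^2$ is $\tr\Cov(L)-\tr(P_z\Cov(L))$, where $P_z$ is the orthogonal projection onto $T_zZ$. Since $P_z$ has rank $\ell$, we have $\tr(P_z\Cov(L))\ge\sigma_1+\dots+\sigma_\ell$. This proves the lemma for $\ell\ne1$.

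For $\ell=1$ we use \eqref{eq:energy} with $b=0$. Put $R^2=\frac14\min L$ and $\chi=\frac1{12}(R^2-d^2)_+^2$, a function of class $C^{1,1}$. Its Hessian has the eigenvalues $d^2-R^2/3$ and $(d^2-R^2)/3$ where $d<R$, and vanishes where $d>R$. Thus $2\,dd^c\chi\le(d^2-R^2/3)\beta$. We mollify both sides and integrate over $Z$. By Stokes' theorem, $\int_Zd(p)^2d\nu\ge R^2/3=\kappa_1$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:height}}
We use two Hermitian metrics on $\cJ_t$. The first is defined over $B^\circ$ and makes the $e_\gamma$ orthonormal. The second is smooth on $B$, and makes the frame $q^{-c_\gamma}e_\gamma$ and its images orthonormal near the respective cusps. Let $\omega_0$ and $\omega_1$ be the induced curvature forms of $N$. Then $\omega_0\ge0$, and $\omega_1=\omega_0+dd^c\phi$ over $B^\circ$, where near $\infty$
$$
\phi=\log\sum|q^{-c_\gamma}e_\gamma|^2-\log\sum|e_\gamma|^2 .
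$$
The function $\Phi(\tau)=\sum_{j=0}^\ell\int_{W_\tau}\phi\,\omega_0^j\wedge\omega_1^{\ell-j}$ on $B^\circ$ satisfies
$$
dd^c\Phi=\pi_*\bigl((\omega_1^{\ell+1}-\omega_0^{\ell+1})\wedge[W]\bigr)\le\pi_*\bigl(\omega_1^{\ell+1}\wedge[W]\bigr).
$$
The right side has total mass $N^{\ell+1}\cdot W$. Near each cusp put $T=-\log|q^{1/M}|^2=4\pi y/M$, and let $\overline\Phi(T)$ be the mean of $\Phi$ on the corresponding circle. By Jensen's formula, $\sum_{\rm cusps}\overline\Phi{}'(T)$ is the mass of $dd^c\Phi$ outside the discs bounded by these circles. Hence
\begin{equation}\label{eq:flux}
N^{\ell+1}\cdot W\ge\sum_{\rm cusps}\liminf_{T\to\infty}\frac{\overline\Phi(T)}T .
\end{equation}

The following estimate holds for every $W$, so by symmetry we only consider the cusp $\infty$. Put $\|\theta_\gamma\|^2=|\theta_\gamma|^2e^{-2\pi ty|p|^2}$ and
$$
u_0=\frac1{2\pi ty}\log\sum\|\theta_\gamma\|^2,\qquad u_1=\frac1{2\pi ty}\log\sum e^{2\pi ty\,d(\gamma)^2}\|\theta_\gamma\|^2 .
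$$
On $A_\tau$ we have $\omega_i=2\pi ty(\beta+dd^cu_i)$ and $\phi=2\pi ty(u_1-u_0)-\pi ny/6$. The cocycle property of the energy gives
\begin{equation}\label{eq:cocycle}
\frac{\Phi(\tau)}{(\ell+1)N^\ell\cdot F\cdot W}=2\pi ty\bigl(E_{W_\tau}(u_1)-E_{W_\tau}(u_0)\bigr)-\frac{\pi ny}6 .
\end{equation}

The term of $\theta_\gamma$ indexed by $x$ has norm $e^{-\pi ty|x+p|^2}$. So $u_0\le o(1)$ as $y\to\infty$, uniformly in $z$. To bound $u_1$ from below, let $x_0\in\RR^n$. For large $t$ there is a point $x\in t^{-1}L^*$ with $|x+x_0|=O(1/t)$ such that $x+p$ has distance at least $1/t$ from the walls of the Voronoi tiling. A single term then dominates $\theta_x$, and uniformly
$$
u_1\ge d(x)^2-d(x+p)^2-o(1)\ge d(x_0)^2-|x_0-p|^2-O(1/t)-o(1).
$$
Thus $u_1\ge\psi_1-O(1/t)-o(1)$, where the implied constant depends only on $L$. By Lemma \ref{lem:energy}, the right side of \eqref{eq:cocycle} is at least $MT(t\kappa_\ell/2-O(1))$ for large $T$. As the widths add up to $12\delta$, the proposition follows from \eqref{eq:flux}. \qed

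\section{Flags of generic hypersurfaces}\label{sec:4}
In this section $\pi:Y\to B$ is a morphism from a complex projective variety onto a smooth projective curve. We assume that the general fibre is smooth and connected of dimension $n\ge1$. We fix a point $o\in B$ and put $F=\pi^*o$.

\begin{theorem}\label{th:slopes}
Let $N$ be a relatively ample line bundle on $Y$ and let $a_0\le\dots\le a_n$ be real numbers. Assume that $h_N(W)\ge(a_0+\dots+a_\ell)/(\ell+1)$ for every horizontal subvariety $W$ of relative dimension $\ell$, where $0\le\ell\le n$. Then for every $x\in\RR$ and $\eps>0$ there is $s_0\geq 1$ such that, for all large multiples $s$ of $s_0$,
$$
h^1\bigl(B,\pi_*N^s\otimes\cO(-\lfloor sx\rfloor o)\bigr)\le s\cdot\rk(\pi_*N^s)\Bigl(\int(x-u)_+\,d\mu_a(u)+\eps\Bigr).
$$
\end{theorem}

The theorem will follow from the next proposition. We extend scalars to an algebraically closed field $\Omega$ of infinite transcendence degree over $\CC$. This changes neither the dimensions of cohomology groups nor, by specialization, the hypotheses on heights.

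\begin{proposition}\label{prop:flag}
Let $Y$ be smooth and let $N$ be a relatively ample $\QQ$-divisor. Let $a_0\le\dots\le a_n$ and $\eps>0$ be rational, and assume that
$$h_N(W)\ge\frac{a_0+\dots+a_\ell}{\ell+1}+2\eps$$
for all horizontal $W$ of relative dimension $\ell$. Put $D_i=N-a_iF$. Then there are smooth varieties $Y_\Omega=V_0\supset V_1\supset\dots\supset V_n$ such that $D_i$ is ample on $V_i$ for $i\le n$, and $V_{i+1}\in\bigl|m_iD_i|_{V_i}\bigr|$ with $m_i\geq1$ for $i<n$.
\end{proposition}

In general $D_i$ is not nef on $Y$. The point is that the nef cone grows when one passes to a generic hypersurface; for $Y=\PP^1\times\PP^n$ this phenomenon appears in \cite{Ot}. Our proof combines three known ideas: the description of subvarieties of low degree in general hypersurfaces \cite{CY}, vector fields with poles of bounded order on universal hypersurfaces \cite{Vo}, and the differentiation argument of \cite{Fa,EKL}.

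\subsection{Subvarieties of low degree}
Part (1) of the next lemma is a consequence of \cite{Be}, and part (2) is Theorem B of Chen and Yang \cite{CY}. We include a short proof. It uses two bounds for the Hilbert function $\mathcal H_Z$ of a variety $Z\subset\PP^R$ of dimension $e$. By \cite{Cha},
\begin{equation}\label{eq:H1}
\mathcal H_Z(m)\le(m+1)^e\deg Z .
\end{equation}
If $Z$ is a component of the zero set of some forms of degree $r$, then \cite[Corollaire 3]{CP} gives $\mathcal H_Z(m)\ge\binom{m-m'+e}{e}\deg Z$ for $m>m'=(R-e)(r-1)$. In particular,
\begin{equation}\label{eq:H2}
\mathcal H_Z(m)\ge\frac{(m/2)^e}{e!}\deg Z\qquad\text{for }m\ge2Rr .
\end{equation}

\begin{lemma}\label{lem:low}
Fix $R$ and $C$. Let $V\subset\PP^R_\Omega$ be defined by a form $f$ of sufficiently large degree $m$, whose coefficients are algebraically independent over $\QQ$.
\begin{enumerate}
\item If $W\subset\PP^R_\Omega$ is a variety with $\dim W\ge2$ and $\deg W\le C$, then $W\cap V$ is irreducible and generically reduced of codimension one in $W$.
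\item If $Z\subset V$ is a variety with $\dim Z\ge1$ and $\deg Z\le Cm$, then $Z=W\cdot V$ as cycles for some variety $W\not\subset V$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Benoist \cite{Be} proved that the forms for which the conclusion fails make up a closed set of codimension at least $m-1$. Since $W$ is defined over a field of bounded transcendence degree, $f$ lies outside this set when $m$ is large.

(2) Put $e=\dim Z$, $\Lambda=8R\cdot R!$ and $r_l=\Lambda^l\lfloor m/\Lambda^{R+1}\rfloor$ for $0\le l\le R$. Choose $W_0\supset\dots\supset W_R\supset Z$, where $W_l$ is a component of the common zero set of all forms of degree $r_l$ vanishing on $Z$. For dimension reasons $W_l=W_{l+1}=:W$ for some $l$. Then $\mathcal H_W(r_{l+1})=\mathcal H_Z(r_{l+1})$, so \eqref{eq:H1} and \eqref{eq:H2} give $m^{\dim W}\deg W=O(m^{e+1})$. Hence either $W=Z$, or $W$ has dimension $e+1$ and bounded degree. In the second case (1) finishes the proof.

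Suppose that $W=Z$. Choose $\mathcal H_Z(r_l)$ points of $Z$ such that every form of degree $r_l$ vanishing at them vanishes on $Z$. Then $Z$ is defined over the algebraic closure of the field generated by these points, which has transcendence degree at most $R\,\mathcal H_Z(r_l)$. The coefficients of $f$ satisfy $\mathcal H_Z(m)$ independent linear equations over this field. Thus $\mathcal H_Z(m)\le R\,\mathcal H_Z(r_l)$. By \eqref{eq:H1} and \eqref{eq:H2} we get $(\Lambda/4)^e\le R\cdot e!$, which is false.
\end{proof}

\subsection{Construction of the flag}\label{ss:flag}
We keep the hypotheses of Proposition \ref{prop:flag}. The case $\ell=0$ shows that $D_0-2\eps F$ is nef. Since $N+cF$ is ample for large $c$, the divisor $D_0$ is ample. Fix a very ample multiple $H$ of $D_0$, and measure all degrees with respect to $H$. We take $H$ so large that the twist by $H$ of the Atiyah bundle of the pair $(\cO(H),\cO(F))$ is globally generated.

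In the rest of the proof, a \emph{constant} depends only on $Y$, $N$, $H$, $a$, $\eps$ and earlier constants, and never on the $m_i$. \emph{Bounded} means bounded by a constant. Only finitely many constants occur.

Let $W\subset Y_\Omega$ be a variety of dimension $j+e$ with $e\ge1$, and let $x\le a_j+\eps$. Then
\begin{equation}\label{eq:pos}
D_0\cdots D_{j-1}\cdot(N-xF)^e\cdot W\ge c_0
\end{equation}
for a constant $c_0>0$. Indeed, if $W$ lies in a fibre, the left side is $N^{j+e}\cdot W$. If $W$ is horizontal, it equals
$$
(N^{j+e-1}\cdot F\cdot W)\bigl((j+e)h_N(W)-a_0-\dots-a_{j-1}-ex\bigr),
$$
and the second factor is at least $\eps$.

We construct the $V_j$ inductively, together with the statement
\begin{equation}\label{eq:nef}
D_j-\eps F\ \text{ is nef on }V_j ,
\end{equation}
which we know for $j=0$. The divisor $D_j$ is a convex combination of $D_j-\eps F$ and $D_0$. So \eqref{eq:nef} implies that $D_j-c_1H$ is nef on $V_j$, for a constant $c_1>0$. In particular $D_j$ is ample on $V_j$.

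Suppose that $V_i$ is defined over a finitely generated extension $K_i\subset\Omega$ of $\CC$ and satisfies \eqref{eq:nef}, where $i<n$. Choose $m_i$ sufficiently large and divisible in terms of $V_i$ and of all the constants. Let $G_\alpha$ be a $K_i$-basis of $H^0(V_i,m_iD_i)$, and let $c_\alpha\in\Omega$ be algebraically independent over $K_i$. We define $V_{i+1}$ as the zero scheme of
$$f_i=\sum c_\alpha G_\alpha$$
and put $K_{i+1}=K_i(c_\alpha)$. By Bertini's theorem $V_{i+1}$ is smooth and irreducible.

It remains to prove \eqref{eq:nef} for $j\ge1$, assuming it for all $i<j$. Write $m=m_0\cdots m_{j-1}$.

\begin{lemma}\label{lem:tower}
Let $C$ be a constant.
\begin{enumerate}
\item Let $W\subset Y_\Omega$ be a variety of degree at most $C$ with $\dim(W\cap V_j)>0$. Then $W\cap V_j$ is irreducible and generically reduced of dimension $\dim W-j$.
\item Let $Z\subset V_j$ be a variety of positive dimension and degree at most $Cm$. Then $Z$ is contained in a variety $W\subset Y_\Omega$ of dimension $\dim Z+j$ and degree at most $Cc_1^{-j}$.
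\end{enumerate}
\end{lemma}

\begin{proof}
Embed $V_i$ in a projective space by a multiple of $D_i$. For large $m_i$, the section $f_i$ is the restriction of a generic form, so Lemma \ref{lem:low} applies. Its second part shows that $V_{i+1}$ contains no curve whose degree is bounded independently of $m_i$. Now (1) follows from its first part by induction on $i$.

For (2), write $Z=W'\cdot V$, where $V$ is the hypersurface which cuts out $V_j$ on $V_{j-1}$. Once $\deg V$ exceeds the degrees of the equations of $V_{j-1}$, B\'ezout's theorem forces $W'\subset V_{j-1}$. Then
$$\deg Z=m_{j-1}D_{j-1}\cdot H^{\dim Z}\cdot W'\ge c_1m_{j-1}\deg W'.$$
We repeat the argument with $W'\subset V_{j-1}$, and so on.
\end{proof}

\subsection{Differential operators}
Consider the sheaf of algebras $\mathcal R=\bigoplus_{s,e\in\ZZ}\cO(sH+eF)$ on $Y_\Omega$. Every $\CC$-linear derivation of $\Omega$ acts on it. By an \emph{operator of degree $l$} we mean a derivation of $\mathcal R$ of the form
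$$
\partial=\xi+\sum h_\alpha\partial_\alpha\qquad\text{(a finite sum)}.
$$
Here $\xi$ is an $\Omega$-linear derivation which shifts the grading by $lH$, the $h_\alpha$ lie in $H^0(Y_\Omega,lH)$, and $\partial_\alpha\in\operatorname{Der}_\CC(\Omega)$. Suppose that $\partial$ preserves the ideal of a subscheme $X$, and let $P\in X$ be a point, not necessarily closed, with residue field $k(P)$. After trivializing $H$ near $P$, we obtain a derivation $\partial(P):\cO_{X,P}\to k(P)$.

\begin{lemma}\label{lem:span}
Let $i\le j$ and $P\in V_i$. On any given finite subset of $\cO_{V_i,P}$, every $\CC$-linear derivation $v:\cO_{V_i,P}\to k(P)$ agrees with a $k(P)$-linear combination of the $\partial(P)$, where $\partial$ runs over the operators of degree one preserving $V_i$.
\end{lemma}

\begin{proof}
For $i=0$ this follows from the choice of $H$. We pass from $i$ to $i+1$. Since $m_i$ is large, Serre vanishing shows that the maps
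\begin{align*}
H^0(Y_\Omega,H)\otimes H^0(V_i,m_iD_i)&\to H^0(V_i,m_iD_i+H),\\
H^0(Y_\Omega,\mathcal I_Q(H))\otimes H^0(V_i,m_iD_i)&\to H^0(V_i,\mathcal I_Q(m_iD_i+H))
\end{align*}
are surjective, the second one for all closed points $Q\in V_i$ at once.

Call a tuple $(h_\alpha)$ in $H^0(Y_\Omega,H)$ a \emph{syzygy} if $\sum h_\alpha G_\alpha=0$ on $V_i$. We claim that the syzygies generate the kernel bundle of $(G_\alpha)$, twisted by $H$. Indeed, let $G=\sum\rho_\alpha G_\alpha$ vanish at $Q$, and choose $h\in H^0(Y_\Omega,H)$ with $h(Q)\neq0$. By the second map, $hG=\sum h'_\alpha G_\alpha$ with $h'_\alpha(Q)=0$. Then $(\rho_\alpha h-h'_\alpha)$ is a syzygy whose value at $Q$ is $h(Q)(\rho_\alpha)$.

Extend the $K_i$-linear derivations $\partial/\partial c_\alpha$ to $\Omega$. They preserve $V_i$ and send $f_i$ to $G_\alpha$. By the first map, every operator of degree one preserving $V_i$ can be written as $\partial'+\sum h_\alpha\,\partial/\partial c_\alpha$ with $\partial'f_i=0$. The operator $\partial'$ preserves $V_{i+1}$.

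Now let $P\in V_{i+1}$. View $v$ as a derivation of $\cO_{V_i,P}$ which kills a local equation of $V_{i+1}$, and add this equation to the finite set. By induction, $v$ agrees on that set with a combination of operators $\partial'(P)$ plus a term $\sum\rho_\alpha\,\partial/\partial c_\alpha$, where $\rho_\alpha\in k(P)$. Evaluating on the equation gives $\sum\rho_\alpha G_\alpha(P)=0$. So $(\rho_\alpha)$ is a combination of values of syzygies. For a syzygy $(h_\alpha)$, the operator $\sum h_\alpha\,\partial/\partial c_\alpha$ preserves $V_{i+1}$. This completes the induction.
\end{proof}

\begin{lemma}\label{lem:tangent}
Let $W\subset Y_\Omega$ be a variety of bounded degree and put $X=(W\cap V_j)_{\rm red}$. There are a bounded integer $l\ge1$ and a section $g$ of $(l-1)H$, not identically zero on $W$, with the following property. At each point $P\in X$ with $g(P)\ne0$, the operators of degree $l$ preserving $X$ span the dual of $\fm_{X,P}/\fm_{X,P}^2$.
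\end{lemma}

\begin{proof}
The varieties $W$ form a bounded family. So $\mathcal I_W$ is generated by boundedly many sections $w_b$ of a bounded multiple of $H$. Consider the matrix $(\partial w_b)|_W$, where $\partial$ runs over the operators of degree one preserving $V_j$. Let $\rho$ be its rank over the function field of $W$. After renumbering, choose $\partial_1,\dots,\partial_\rho$ such that $g=\det(\partial_iw_b)_{i,b\le\rho}$ is non-zero on $W$. If $\rho=0$, put $g=1$.

By Cramer's rule, each $\partial$ gives an operator $\widehat\partial=g\partial-\sum g_i\partial_i$ which kills $w_1,\dots,w_\rho$. The remaining $\widehat\partial w_b$ are minors of size $\rho+1$, so they vanish on $W$. Hence $\widehat\partial$ preserves $W\cap V_j$. It also preserves $X$, because derivations preserve the radical of an invariant ideal in characteristic zero.

A linear form on $\fm_{X,P}/\fm_{X,P}^2$ extends to a $\CC$-linear derivation $v:\cO_{X,P}\to k(P)$. Apply Lemma \ref{lem:span} to $v$ and to the finite set made of the $w_b$ and of generators of the maximal ideal. As $g(P)\ne0$, the derivation $v$ agrees there with a combination of the $\widehat\partial(P)$ and the $\partial_i(P)$. Evaluating on $w_1,\dots,w_\rho$ shows that the coefficients of the $\partial_i(P)$ vanish.
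\end{proof}

\subsection{Proof of Proposition \ref{prop:flag}}
Suppose that \eqref{eq:nef} fails. Then there is a real number $x\in(a_0,a_j+\eps)$ such that $D=N-xF$ is nef but not ample on $V_j$. By the Nakai criterion for real divisors \cite[Theorem 2.3.18]{La}, there is a variety $Z_0\subset V_j$ of positive dimension on which $D$ is not big. We prove the following statement.

\smallskip
\emph{If $Z_0$ lies in a variety $W\subset Y_\Omega$ of bounded degree, then it lies in a variety of bounded degree and smaller dimension.}
\smallskip

\noindent Starting from $W=Y_\Omega$ and applying this $n+1$ times, we reach a contradiction.

Take $X$, $l$ and $g$ from Lemma \ref{lem:tangent}. If $g$ vanishes on $Z_0$, a component of $W\cap\{g=0\}$ has the required property. So assume that it does not.

By Lemma \ref{lem:tower}~(1), $X$ is a variety of dimension $e=\dim W-j$ with class $mD_0\cdots D_{j-1}\cdot W$. By \eqref{eq:pos} we have $D^e\cdot X\ge c_0m$, while $D^{e-1}\cdot H\cdot X$ and $\deg X$ are $O(m)$. Siu's criterion \cite[Theorem 2.2.15]{La} says that $A-A'$ is big on $X$ if $A$ and $A'$ are nef and $A^e>eA^{e-1}\cdot A'$. Therefore $D-2c_2H$ is big on $X$ for a rational constant $0<c_2<1$. Choose a rational number $x'\in[x,a_j+\eps]$ such that $D'=N-x'F-2c_2H$ is still big on $X$. For a large and divisible $s$, choose $0\ne\varphi\in H^0(X,sD')$.

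Put $\nu=\lfloor c_2s/((n+1)l)\rfloor$. For $0\le i\le n+1$, let $S_i$ be the set of sections obtained from $\varphi$ by applying at most $i\nu$ operators of degree $l$ preserving $X$. Each of them is a section of $sD'+bH$ for some $0\le b\le c_2s$. The difference $sD-(sD'+bH)$ is ample, and $D$ is not big on $Z_0$. So all these sections vanish on $Z_0$.

Choose $Z^{(0)}\supset\dots\supset Z^{(n+1)}\supset Z_0$, where $Z^{(i)}$ is a component of the common zero set of $S_i$. For dimension reasons $Z^{(i)}=Z^{(i+1)}=:Z$ for some $i$, and $Z\ne X$ since $\varphi\ne0$. At the generic point $P$ of $Z$ we have $g(P)\neq0$, so our operators span the dual of $\fm_{X,P}/\fm_{X,P}^2$. A germ of order exactly $b$ at $P$ therefore has a $b$-fold derivative which is non-zero at $P$. Since $S_{i+1}$ vanishes on $Z$, every section in $S_i$ has order greater than $\nu$ at $P$.

There is a constant $C$ such that $CsH-(sD'+bH)$ is globally generated for all $0\le b\le c_2s$ and large $s$. Hence $Z$ is a component of the base locus of a subsystem of $|CsH|$ on $X$, all of whose members have order greater than $\nu$ along $Z$. Let $e'$ be the codimension of $Z$ in $X$. B\'ezout's inequality for $e'$ general members gives
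$$
\nu^{e'}\deg Z\le(Cs)^{e'}\deg X .
$$
Thus $\deg Z/m$ is bounded. By Lemma \ref{lem:tower}~(2), $Z$ lies in a variety of bounded degree and of dimension $\dim Z+j<\dim W$. This variety contains $Z_0$. \qed

\subsection{Proof of Theorem \ref{th:slopes}}
We first reduce to the situation of Proposition \ref{prop:flag}. Resolve $Y$ by blowing up an ideal $\mathcal I$ cosupported in finitely many fibres, with exceptional divisor $E$. Choose $c$ and a rational $\rho_0>0$ such that $N+cF$ is ample on $Y$ and $N+cF-\rho_0E$ is ample on the resolution. For a small rational $\rho>0$, the divisor $N'=N-\rho\rho_0E$ is relatively ample. Since $N'+cF$ is the sum of $(1-\rho)(N+cF)$ and an ample class, we have
$$h_{N'}(W)+c\ge(1-\rho)^{n+1}(h_N(W)+c)$$
for all horizontal $W$. For large multiples $s$ of a suitable integer, the direct image of $sN'$ is $\pi_*(\mathcal I^{s\rho\rho_0}N^s)$. This is a subsheaf of $\pi_*N^s$ of full rank, so its twists have at least as much $H^1$. The integral in the theorem is continuous in $a$. After lowering the $a_i$ slightly, we may therefore assume that we have a flag as in Proposition \ref{prop:flag}.

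Let $s$ run over the multiples of an integer $s_0$ which divides all $m_i$ and makes $s_0N$ integral. Put $b_i(s,e)=h^1(B,\pi_*\cO_{V_i}(sN-eF))$. By relative Serre vanishing there is $s_1$ such that the restriction sequence for $V_{i+1}\subset V_i$ gives
$$
b_i(s,e)\le b_i(s-m_i,\,e-m_ia_i)+b_{i+1}(s,e)\qquad(s\ge s_1).
$$
For $0\le s<s_1$ we have $b_i(s,e)=O(|e|+1)$. The curve $V_n$ has degree $d_n=m_0\cdots m_{n-1}N^n\cdot F$ over $B$, and $N\cdot V_n\ge a_nd_n$. So $b_n(s,e)\le d_n(e-sa_n)_++O(1)$ for $s\geq0$.

We iterate these inequalities, starting from $e=\lfloor sx\rfloor$. There are $O(s^{n-1})$ remainder terms, each of size $O(s)$. We obtain
$$
b_0(s,e)\le d_n\sum_\alpha\Bigl(sx-\sum_{i<n}\alpha_im_ia_i-\Bigl(s-\sum_{i<n}\alpha_im_i\Bigr)a_n\Bigr)_++O(s^n),
$$
where $\alpha\in\ZZ_{\ge0}^n$ satisfies $\sum\alpha_im_i\le s$. This is a Riemann sum over the simplex, and it equals
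$$
s^{n+1}\,\frac{N^n\cdot F}{n!}\Bigl(\int(x-u)_+\,d\mu_a(u)+o(1)\Bigr).
$$
Since $\rk\pi_*N^s\sim s^n(N^n\cdot F)/n!$, the theorem follows. \qed

\section{The weights of generators}\label{sec:5}
We now combine \S\ref{sec:3} and \S\ref{sec:4}. For a lattice $L$, call a sequence $0=a_0<a_1\le\dots\le a_n$ \emph{admissible} if
$$
a_0+\dots+a_\ell\le6(\ell+1)\kappa_\ell,\qquad 1\le\ell\le n .
$$
The partial sums of the sequence \eqref{eq:a} are $6(\ell+1)(\sigma_1+\dots+\sigma_\ell)$. So it is admissible by Lemma \ref{lem:min}, and its measure $\mu_a$ has mean $6I(L)$.

We shall use one elementary remark. If a graded free $M_*$-module embeds in another one, then the $i$-th smallest generator weight of the larger module is at most that of the submodule.

\begin{proposition}\label{prop:tail}
Let $L$ be even and let $a$ be admissible. For every $x\in\RR$,
$$
\limsup_{t\to\infty}\frac1{r(t)}\sum_i\Bigl(x+\frac{k_i(t)}t\Bigr)_+\le\int(x-u)_+\,d\mu_a(u).
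$$
\end{proposition}

\begin{proof}
Fix a large $t_0$. By Proposition \ref{prop:height}, Theorem \ref{th:slopes} applies to $Y_{t_0}$ with the sequence $\delta(t_0a_\ell-C)$ and the number $\delta t_0x$. Put $t=st_0$. As $\pi_*N^s\subset\cJ_t$ has full rank, Lemma \ref{lem:split} and Riemann--Roch show that the $h^1$ in that theorem is at least $\delta\sum_i(tx+k_i(t))_+-2r(t)$. This proves the inequality up to an error $O(1/t_0)$, as $t$ runs over the multiples of some integer $t_1$.

For general $t$, write $t=t'+j$ with $t_1\mid t'$ and $1\le j\le t_1$. Multiplication by a fixed non-zero form of index $j$ embeds $J^{\w}_{*,L,t'}$ in $J^{\w}_{*,L,t}$. If the weights are in increasing order, we get $k_i(t)\le k_i(t')+O(1)$ for $i\le r(t')$. The other $O(t^{n-1})$ weights are at most $n/2$. So the same estimate holds for all $t\to\infty$. Finally we let $t_0\to\infty$.
\end{proof}

\begin{theorem}\label{th:weights}
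Let $L$ be even and let $a$ be the sequence \eqref{eq:a}. Then $k_i(t)\ge-a_nt$ for all $i$ and $t$. For every convex function $g$,
$$
\limsup_{t\to\infty}\frac1{r(t)}\sum_ig\Bigl(-\frac{k_i(t)}t\Bigr)\le\int g\,d\mu_a .
$$
Both bounds are attained for $L=nA_1$.
\end{theorem}

\begin{proof}
The inequality holds for affine $g$ by \eqref{eq:mean}, and for $g(u)=(x-u)_+$ by Proposition \ref{prop:tail}. Hence it holds for all convex piecewise linear $g$ with finitely many pieces. Taking $g(u)=(u-a_n)_+$, we see that for each $x>a_n$ only $o(r(t))$ generators have weight below $-xt$.

Suppose that $\varphi\ne0$ has index $t_0$ and weight less than $-a_nt_0$. Multiplication by $\varphi^s$ embeds $J^{\w}_{*,L,\lfloor\eps s\rfloor}$ in $J^{\w}_{*,L,t}$, where $t=st_0+\lfloor\eps s\rfloor$. If $\eps>0$ is small, a positive proportion of the generators of index $t$ then have weight below $-xt$ for some $x>a_n$. This contradiction proves the first claim. All numbers $-k_i(t)/t$ now lie in $[-n/2,a_n]$, and the second claim follows by uniform approximation.

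For $A_1$ the weights are $0,-2,\dots,-2t$ and $-1,-3,\dots,-(2t-3)$ (see \cite{EZ}). The module for $nA_1$ is the $n$-th tensor power of that for $A_1$. So its least weight is $-2nt$, and the limit distribution is that of a sum of $n$ independent variables uniform on $[0,2]$. Here $a_\ell=2\ell$. Ordering the $n$ variables and passing to their successive differences shows that this distribution is $\mu_a$.
\end{proof}

The next corollary no longer mentions Jacobi forms.

\begin{corollary}\label{cor:det}
Let $L\subset\RR^n$ be any lattice and let $a$ be admissible for $L$. Then
$$n!\,\det L\ge a_1\cdots a_n .$$
\end{corollary}

\begin{proof}
The sequence $(1-\eps)a$ is admissible for all lattices near $L$, and the statement is invariant under scaling. So we may assume that $L$ is even.

Fix $\tau$. By ampleness there is $x\in(0,a_1)$ such that, for large $t$, the theta functions of index $t$ on $A_\tau$ generate all jets of order at most $xt$ at $z=0$. By Lemma \ref{lem:split}, the generators of $J^{\w}_{*,L,t}$ restrict to a basis of these theta functions. A generator with $-k_i(t)>j$ has zero $j$-jet. Hence
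$$
\#\{i:-k_i(t)\le j\}\ge\binom{n+j}n,\qquad0\le j\le xt .
$$
The left side in Proposition \ref{prop:tail} is therefore at least $\int_0^xu^n\,du/(n!\det L)$. For $0\le u\le a_1$ we have $\mu_a([0,u])=u^n/(a_1\cdots a_n)$. So the right side equals $\int_0^xu^n\,du/(a_1\cdots a_n)$.
\end{proof}

\section{The slicing inequality for Voronoi cells}\label{sec:6}
In this section $L\subset\RR^n$ is an arbitrary lattice. We begin with the case of scalar covariance.

\begin{proposition}\label{prop:iso}
If $\Cov(L)=\sigma\cdot\mathrm{Id}$, then $\det L\ge(12\sigma)^n$, with equality only if $L$ is similar to $\ZZ^n$.
\end{proposition}

\begin{proof}
Put $c=12\sigma$. The sequence $a_\ell=c\ell$ is admissible, so Corollary \ref{cor:det} gives the inequality. Suppose that equality holds and $n\ge2$. If $\min L>c$, then the sequence stays admissible when $(a_1,a_2)$ is replaced by $(c+\eps,2c-\eps)$ with $\eps>0$ small. This increases the product, which is impossible. So $\min L=c$. By Lemma \ref{lem:min} we have an orthogonal decomposition $L=\ZZ v\oplus L'$ with $|v|^2=c$. We conclude by induction applied to $L'$.
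\end{proof}

The passage to stable lattices follows the method of Shapira and Weiss \cite{ShW} and of Regev and Stephens-Davidowitz \cite[\S6]{RS}. The first variation used in it is due to Zamir and Feder \cite{ZF}.

\begin{theorem}\label{th:stable}
If $L$ is stable, then $I(L)\le n/12$, with equality if and only if $L\cong\ZZ^n$.
\end{theorem}

\begin{proof}
We use induction on $n$, the case $n=1$ being clear. The set of stable lattices is compact, and $I(\ZZ^n)=n/12$. It suffices to show that any maximizer $L$ of $I$ on this set is isometric to $\ZZ^n$.

Suppose that $L$ has a primitive sublattice $L'\ne0,L$ of determinant $1$. Then $L'$ and $L/L'$ are stable. By \eqref{eq:sub} and induction, $I(L)\le n/12$. Equality must hold, so $\Vor(L)$ is a unit cube and $L\cong\ZZ^n$.

Otherwise all lattices of determinant $1$ near $L$ are stable. Let $S$ be a symmetric matrix of trace zero. Then $I(e^{sS}L)$ is the mean of $\min_{v\in L}|e^{sS}(x-v)|^2$ over $x\in\Vor(L)$. At $s=0$ the minimum is attained only at $v=0$, for almost all $x$. So the derivative at $s=0$ exists and equals $2\tr(S\Cov(L))$. It must vanish for all $S$, so $\Cov(L)$ is scalar. Proposition \ref{prop:iso} now gives $I(L)\le n/12$, and equality forces $L\cong\ZZ^n$.
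\end{proof}

To remove the assumption of stability we need the following form of the theorem. We write $\|A\|$ for the Hilbert--Schmidt norm.

\begin{lemma}\label{lem:HS}
Let $\Lambda$ be a stable lattice in a Euclidean space, and let $A$ be a linear isomorphism onto another Euclidean space. Then $12\,I(A\Lambda)\le\|A\|^2$, with equality only if $A\Lambda$ has an orthogonal basis.
\end{lemma}

\begin{proof}
Let $0=L_0\subset\dots\subset L_m=A\Lambda$ be the canonical filtration \cite{Gr}. Its quotients are scalar multiples of stable lattices, of ranks $n_i$, and the numbers $\rho_i=\det(L_i/L_{i-1})^{1/n_i}$ increase with $i$. By \eqref{eq:sub} and Theorem \ref{th:stable}, we have $12\,I(A\Lambda)\le\sum n_i\rho_i$. In case of equality $\Vor(A\Lambda)$ is a box, so $A\Lambda$ has an orthogonal basis.

Define $\rho_i'$ in the same way from the filtration $A^{-1}L_i$ of $\Lambda$. By stability, the partial sums of the numbers $n_i\log\rho_i'$ are non-negative and their total is zero. Abel summation gives $\sum n_i\rho_i\log\rho'_i\le0$. In orthonormal bases adapted to the two filtrations, $A$ is block triangular, and its diagonal blocks satisfy $|\det A_i|^{2/n_i}=\rho_i/\rho'_i$. Hence
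$$
\|A\|^2\ge\sum n_i\frac{\rho_i}{\rho'_i}\ge\sum n_i\rho_i(1-\log\rho_i')\ge\sum n_i\rho_i ,
$$
which proves the lemma.
\end{proof}

\begin{theorem}\label{th:slicing}
For every lattice $L\subset\RR^n$ we have $\det\Cov(L)\le12^{-n}\det L$. Equality holds if and only if $L$ has an orthogonal basis.
\end{theorem}

\begin{proof}
Put $S=(12\Cov(L))^{1/2}$. Choose a primitive sublattice $0\ne L'\subset L$ for which $\rho=\det(S^{-1}L')^{1/\rk L'}$ is minimal. Then $\Lambda=\rho^{-1/2}S^{-1}L'$ is stable. Let $P$ be the orthogonal projection onto the span of $L'$. The map from $\Lambda$ to $L'$ is a restriction of $\rho^{1/2}PS$. So Lemma \ref{lem:HS} gives
$$
I(L')\le\frac\rho{12}\|PS\|^2=\rho\,\tr(P\Cov(L)).
$$

If $x$ is uniform on $\Vor(L)$, then $x-Px$ is uniform modulo $L/L'$. Its mean square norm is therefore at least $I(L/L')$. Together with \eqref{eq:sub} this gives
$$
\tr(P\Cov(L))\le I(L)-I(L/L')\le I(L').
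$$
Thus $\rho\ge1$. In particular $\det(S^{-1}L)\ge1$, which is the required inequality.

If equality holds, we may take $L'=L$ and $\rho=1$. Then Lemma \ref{lem:HS} holds with equality, so $L$ has an orthogonal basis. Conversely, the Voronoi cell of such a lattice is a box, for which equality is clear.
\end{proof}

\begin{corollary}\label{cor:Mink}
Every stable lattice in $\RR^n$ has covering radius at most $\sqrt n/2$. For every lattice $L\subset\RR^n$ of determinant $1$ and every $x\in\RR^n$, there is $v\in L$ with $\prod_{i=1}^n|x_i-v_i|\le2^{-n}$.
\end{corollary}

\begin{proof}
Magazinov \cite{Ma} proved that the covering radius $R$ of any lattice satisfies $R^2\le3I(L)$. So the first claim follows from Theorem \ref{th:stable}. Solan \cite{So} proved that every lattice of determinant $1$ is mapped to a stable lattice by a positive diagonal matrix of determinant $1$. Such a matrix preserves the product of the coordinates. The second claim now follows from the first and the inequality of arithmetic and geometric means.
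\end{proof}

\begin{remark}
Our argument needs the lattice in order to form the varieties $A_\tau$. It therefore says nothing about the isotropic constant of a general symmetric convex body. It also does not decide the conjecture in \cite{RS} that $\ZZ^n$ has the largest theta function among stable lattices.
\end{remark}

\end{document}
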